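\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\smallskip\noindent\emph{Proof.}}{\hfill$\square$\bigbreak}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\zl{{\Z}_\ell}
\def\ql{{\Q}_\ell}
\def\qzl{\ql/\zl}
\def\O{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\CH{{\mathrm{CH}}}
\def\Pic{{\mathrm{Pic}}}
\def\Aut{{\mathrm{Aut}}}
\def\Spec{{\mathrm{Spec}}}
\def\res{{\mathrm{res}}}
\def\spe{{\mathrm{sp}}}
\def\rig{{\mathrm{rig}}}
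\def\crys{{\mathrm{crys}}}
\def\conv{{\mathrm{conv}}}
\def\sm{{\mathrm{sm}}}
\def\ol#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}
\def\ot{\otimes}
\def\lra{\longrightarrow}

\begin{document}

\title{Degrees of curves on generic hypersurfaces in $\P^4$ in positive
characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\bigskip
\begin{abstract}
We determine the greatest common divisor of the degrees of the curves on a
generic hypersurface of degree $d\geq 6$ in $\P^4$ over an algebraically closed
field of characteristic $p>0$. It is $d/2$ if $p=2$ and $d$ is even, and it is
$d$ in all other cases. So the degree conjecture of Griffiths and Harris holds
in every odd characteristic, also when $p$ divides $d$, and in characteristic
$2$ it fails exactly for even $d$. The proof attaches to each curve a canonical
$\ell$-adic class on its complement, by means of a de Rham--Witt form of Nori's
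connectivity theorem. We then compute the residues of this class at the double
points of singular hypersurfaces, modulo $\Z$ rather than modulo $\zl$.
\end{abstract}

\section{Introduction}

Let $X\subset\P^4$ be a smooth hypersurface of degree $d$ over an algebraically
closed field. The degrees of the $1$-cycles on $X$ form a subgroup
$\deg\CH_1(X)$ of $\Z$, which contains $d$ because of the plane sections.
Griffiths and Harris \cite{GH} conjectured that this subgroup is $d\Z$ when $X$
is a very general complex hypersurface and $d\geq 6$. The bound on $d$ is
needed since $X$ contains a line if $d\leq 5$.
\medbreak

Koll\'ar \cite{Ko} found the first degrees $d$ for which $\deg\CH_1(X)\neq\Z$,
by degenerating $X$ to a projection of another threefold. Paulsen \cite{Pau}
combined several such degenerations and proved the conjecture for a set of
degrees of positive density, the smallest being $5005$. These degrees are prime
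to $6$, and their prime factors are small compared with $d$. Totaro \cite{To}
adapted Koll\'ar's method to positive characteristic, where it again gives
partial divisibility for special values of $d$.
\medbreak

In this paper we answer the question for all $d\geq 6$ in all positive
characteristics. We call $X$ {\it generic} if it is defined by a form whose
coefficients are algebraically independent over the prime field. Over an
uncountable field a very general hypersurface is generic. Our main result is:

\begin{thm}\label{main}
Let $X\subset\P^4$ be a generic hypersurface of degree $d\geq 6$ over an
algebraically closed field of characteristic $p>0$. Then
$$
\deg\CH_1(X)=
\begin{cases}
\frac d2\,\Z&\text{if $p=2$ and $d$ is even},\\
d\,\Z&\text{otherwise}.
\end{cases}
$$
\end{thm}

For example, every curve on a generic sextic in characteristic $3$ has degree
divisible by $6$. In characteristic $2$ every curve on a generic sextic has
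degree divisible by $3$, and some have odd degree. In all cases the cycle map
$\CH^2(X)\ot\zl\to H^4(X,\zl(2))$ has cokernel $\zl/d$ for $\ell\neq p$.
A generic hypersurface in characteristic $0$ specializes to a generic one in
characteristic $3$, and specialization preserves degrees. So Theorem
\ref{main} also implies the conjecture in its original form.
\medbreak

Over the complex numbers, Green \cite{Gr} and Voisin (see \cite{Vo}, Chap.~7)
proved that the Abel--Jacobi map of $X$ has torsion image. Our proof gives the
following integral statement in characteristic $p$.

\begin{thm}\label{mainAJ}
Let $K$ be the field generated over $\F_p$ by the coefficients of a generic
form of degree $d\geq 6$, and let $X\subset\P^4_{\ol K}$ be the hypersurface it
defines. For every $\ell\neq p$ the Abel--Jacobi map
$$
\CH^2(X)_{\hom}\lra\varinjlim_{L}H^1\big(L,H^3(X,\zl(2))\big)
$$
is zero. Here $L$ runs over the finite extensions of $K$ in $\ol K$.
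\end{thm}

The first step, carried out in \S3, is Theorem \ref{mainAJ} with
$\ql$-coefficients. Asakura and Saito \cite{AS} proved the vanishing of the
primitive part of an $\ell$-adic regulator for generic surfaces in
characteristic $0$, by spreading out and applying Nori's connectivity theorem
\cite{No}. We spread out in the same way. As Hodge theory is not available, we
prove connectivity for logarithmic de Rham--Witt sheaves and pass from $p$ to
$\ell$ by means of $L$-functions. For a curve $Z$ of degree $e$ and a plane
section $C$, the outcome is a canonical class $a_Z\in H^3(X-Z-C,\ql(2))$ with
boundary $Z-\frac edC$.
\medbreak

The second step, in \S4, is to specialize $a_Z$ to a hypersurface with an
ordinary double point and to take its residue there. This residue is invariant
under deformation modulo {\it integral} divisor classes. That is why
$\ell$-adic cohomology can control the $p$-part of $e$. By letting $X$
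degenerate to the union of a quadric cone and another hypersurface, we show
that the residue has order at most $2$. In \S5 we remove the factor $2$ for odd
$p$. We then deduce the divisibility of $e$ by specializing to a hypersurface
containing a plane. The Appendix shows that for $p=2$ the Frobenius morphism
produces a cycle of degree $d/2$. The standard facts that we use are collected
in \S2.

\bigskip
\noindent{\it Notations}.
Throughout \S\S2--5 we fix $p$, a prime $\ell\neq p$ and $d\geq 6$. We write
$\P=\P^4_{\F_p}$, and $h$ for the hyperplane class. Let $\Lambda$ be the plane
$x_3=x_4=0$. Let $A$ be the open subset of the affine space of forms of degree
$d$ consisting of the forms that do not vanish identically on $\Lambda$. Let
$\cX\subset\P\times A$ be the universal hypersurface and
$\cC=\cX\cap(\Lambda\times A)$. The open subset of $A$ over which $\cX$ is
smooth is $A^\sm$. Let $K$ be the function field of $A$ and $G=\Aut(\ol K/K)$.
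From now on $X$ and $C$ are the fibers of $\cX$ and $\cC$ over $\ol K$.

Every generic hypersurface in characteristic $p$ is obtained from $X$ by a field
extension. Such an extension does not change the set of degrees of curves,
since a nonempty Hilbert scheme over $\ol K$ has a $\ol K$-point. So it suffices
to prove Theorem \ref{main} for $X$.

A {\it node} of a hypersurface is a double point whose projectivized tangent
cone is a smooth quadric surface.

\section{Review on specialization, residues and monodromy}

In 2.1 and 2.2, cohomology is \'etale cohomology with coefficients in
$\Z/\ell^n$. Passing to limits gives the same statements for $\zl$, $\ql$ and
$\qzl$.

\medbreak\noindent
{\bf 2.1:}
Let $T$ be a normal integral $\F_p$-scheme, quasi-compact and separated, whose
function field is algebraically closed. Let $\eta$ be its generic point. The
local rings of $T$ are strictly henselian. Hence for $U$ smooth of finite
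presentation over $T$, the smooth base change theorem gives
$H^i(U)\cong H^i(U_\eta)$, and likewise with supports. For a geometric point
$s$ of $T$, restriction to the fiber therefore defines
$$
\spe\;:\;H^i(U_\eta)\lra H^i(U_s).
$$
These maps commute with restriction to open subsets and with the boundary maps
of localization sequences. They send the class of the generic fiber of a flat
family of subschemes to the class of the special fiber (\cite{SGA4h}, Cycle,
2.3). We often take $T=\Spec(R)$ for a valuation ring $R$ with algebraically
closed fraction field. In that case the closure of any subvariety of $U_\eta$
is flat and of finite presentation.

\medbreak\noindent
{\bf 2.2:}
Let $W$ be a smooth threefold over an algebraically closed field. Let
$i:\Theta\hookrightarrow W$ be a smooth projective surface, possibly
disconnected, and let $\Gamma\subset W$ be closed of dimension $\leq 1$. Let
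$\Gamma_j$ be the irreducible curves in $\Gamma$ that are not contained in
$\Theta$. By purity, $H^3_{\Gamma-\Theta}(W-\Theta)=0$ and
$H^4_{\Gamma-\Theta}(W-\Theta)(2)$ is free on the classes of the $\Gamma_j$. So
$H^4_{\Theta\cup\Gamma}(W)(2)$ is the direct sum of $H^2(\Theta)(1)$ and the
free module on the classes $[\Gamma_j]$. For $b\in H^3(W-\Theta-\Gamma)(2)$ we
write accordingly
$$
\partial b=\res_\Theta(b)+\sum_j n_j[\Gamma_j],\qquad
\res_\Theta(b)\in H^2(\Theta)(1).
$$
The residue $\res_\Theta(b)$ does not change if we enlarge $\Gamma$ or replace
$W$ by a neighborhood of $\Theta$. The localization sequence gives
\begin{equation}\label{sumres}
i_*\res_\Theta(b)+\sum_j n_j[\Gamma_j]=0\quad\text{in }H^4(W)(2).
\end{equation}

\medbreak\noindent
{\bf 2.3:}
The discriminant $A-A^\sm$ is an irreducible divisor. Let $R$ be a valuation
ring of $\ol K$ centered at its generic point, and let $s$ be the closed point
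of $\Spec(R)$. Then $X_s$ has one singular point, which is a node outside
$\Lambda$, and $C_s$ is smooth. Let $\delta\in H^3(X,\zl)$ be the vanishing
cycle. We ignore Tate twists in this paragraph. Picard--Lefschetz theory
(\cite{SGA7}, XV) gives an exact sequence
\begin{equation}\label{van}
H^3(X_s-C_s,\qzl)\lra H^3(X-C,\qzl)
\overset{\langle\ ,\delta\rangle}{\lra}\qzl .
\end{equation}
Since $\cX$ is regular, it also gives an element $\sigma$ of the inertia group
with
\begin{equation}\label{PL}
\sigma m=m+\langle m,\delta\rangle\,\delta\quad
\text{for all }m\in H^3(X-C,\qzl).
\end{equation}
The fibers have odd dimension, so this holds also for $p=2$. We use two further
facts (\cite{SGA7}, XVIII; \cite{De}, 4.2--4.4).
\begin{itemize}
\item[(a)]
The $G$-conjugates of $\delta$ generate the free $\zl$-module $H^3(X,\zl)$.
\item[(b)]
The geometric monodromy group is Zariski dense in the symplectic group of
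$H^3(X,\ql)$. In particular its open subgroups have no nonzero invariants.
\end{itemize}

We also need the following form of Deligne's Noether--Lefschetz theorem
(\cite{SGA7}, XIX).

\begin{lem}\label{NL}
Let $k$ be a finitely generated field of characteristic $p$. Let
$\Sigma\subset\P_k$ be the intersection of two hypersurfaces of degrees $2$ and
$d-2$ which map to the generic point of the space of such pairs. Then a class
in $H^2(\Sigma_{\ol k},\ql(1))$ fixed by an open subgroup of $\Aut(\ol k/k)$
lies in $\ql\cdot h$.
\end{lem}

\begin{pf}
We may assume that $k$ is the function field of the space of pairs. The
primitive cohomology is an irreducible representation. Indeed it is spanned by
conjugate vanishing cycles of square $-2$, whose reflections belong to the
monodromy group (\cite{SGA7}, XV and XVIII; see \cite{De}, 4.2 for $p=2$). The
primitive classes with open stabilizer form a subrepresentation. If it were
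nonzero, the Galois group would act through a finite quotient. Then for every
smooth surface of this type over a finite field $\F_q$, all Frobenius
eigenvalues on $H^2$ would be $q$ times roots of unity. But a general such
surface is ordinary \cite{Il2} and has $p_g>0$, so one eigenvalue is a $p$-adic
unit.
\end{pf}

\noindent
{\bf 2.4:}
On a smooth $\F_p$-variety, lisse $\ell$-adic sheaves and overconvergent
$F$-isocrystals share the following properties. Their cohomology satisfies the
trace formula and Poincar\'e duality. If an object is pure of weight $w$, then
its $H^i_c$ has weights $\leq w+i$. A mixed object has a weight filtration. See
\cite{De}, \cite{Ke3} and the summary in \cite{DA}, \S3.5. Here $\ell$-adic
cohomology is taken over $\ol\F_p$, and coefficient fields may be extended.

We use two more theorems of Kedlaya.
\begin{itemize}
\item[(a)]
The functor from overconvergent to convergent $F$-isocrystals is fully faithful
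\cite{Ke1}.
\item[(b)]
Let $T$ be smooth and affine, let $\pi:\A^1\times T\to T$ be the projection,
and let $\cE$ be an overconvergent $F$-isocrystal on $\A^1\times T$. After
shrinking $T$, the kernel $R^0\pi_*\cE$ and the cokernel $R^1\pi_*\cE$ of the
connection along $\A^1$ are overconvergent $F$-isocrystals (\cite{Ke3}, \S3.2).
\end{itemize}
In (b) the kernel and cokernel are projective modules, so their formation
commutes with passage to closed fibers. If $R^0\pi_*\cE=0$, then the de Rham
complex of $\cE$ is quasi-isomorphic to that of $R^1\pi_*\cE$ shifted by one.
Hence $H^1_\rig(\A^1\times T,\cE)=H^0_\rig(T,R^1\pi_*\cE)$ in that case.

\section{Canonical class of a $1$-cycle}

Let $f:\cX\to A$ be the projection and put $V=R^3f_*\ql(2)$ on $A^\sm$. This
lisse sheaf is pure of weight $-1$.

\begin{thm}\label{GV}
Let $B$ be a connected scheme, \'etale and of finite type over $A^\sm$. Then
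$H^1(\pi_1(B),V)=0$.
\end{thm}

\begin{rem}\rm
Claims \ref{koszul} and \ref{coh} below follow the method of Green \cite{Gr},
Nori \cite{No} and Paranjape \cite{Pa}. We give the proofs because we need them
in all characteristics. Ambrosi \cite{Am} used a comparison of $\ell$-adic and
$p$-adic coefficients in a similar way to study N\'eron--Severi groups in
families.
\end{rem}

\begin{pf}
Put $R_n=H^0(\P,\O(n))$ and let $M$ be the kernel of the evaluation map
$R_d\ot\O_\P\to\O_\P(d)$.

\begin{claim}\label{koszul}
$H^r(\P,\Omega^{4-a}_\P\ot\wedge^bM(m))=0$ if $r\geq 1$, $m\geq 6$ and
$a+b\leq r+1$.
\end{claim}

For $b=0$ this is Bott's formula. If $b\geq 1$ and $r\geq 2$, the exact sequence
$$
0\to\wedge^bM\to\wedge^bR_d\ot\O_\P\to\wedge^{b-1}M(d)\to 0
$$
reduces the case $(r,b,m)$ to $(r-1,b-1,m+d)$. So let $r=1$.

Suppose $b=1$. The bundle $M$ is $1$-regular and $\Omega^c_\P$ is
$(c+1)$-regular. Hence $\Omega^{4-a}_\P\ot M$ is $6$-regular, which suffices.

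It remains to treat $b=2$, $a=0$. Put $n=m-5\geq 1$. We have to show that
$$
\wedge^2R_d\ot R_n\lra R_d\ot R_{n+d}\lra R_{n+2d}
$$
is exact in the middle. For a monomial $\mu$ of degree $n+2d$ and a monomial
$u$ of degree $d$ dividing it, write $[u]=u\ot\mu/u$. The kernel of the second
map is spanned by the differences $[u]-[u']$ in which $u'$ arises from $u$ by
exchanging one variable. The least common multiple of $u$ and $u'$ has degree
$d+1$. As $n\geq 1$, there is a monomial $w$ of degree $d$ such that both $uw$
and $u'w$ divide $\mu$. Then $[u]-[w]$ and $[u']-[w]$ lie in the image of the
first map. This proves the claim.
\medbreak

In the next three claims $B$ is any affine scheme that is {\it smooth} over
$A^\sm$. All differentials are taken over $\F_p$. Put
$$
\cK^i=\ker\big(\Omega^i_{\P_B}\to\Omega^i_{\cX_B}\big)
=\Omega^i_{\P_B}(\log\cX_B)(-d).
$$

\begin{claim}\label{coh}
$H^j(\P_B,\cK^i)=0$ if $j\leq 3$ and $i+j\leq 5$.
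\end{claim}

Let $F$ be the equation of $\cX_B$. The map $T_B\to R_d\ot\O_B$,
$v\mapsto v(F)$, is surjective. So $\cX_B\to\P$ is smooth and there is an exact
sequence of vector bundles on $\P_B$
$$
0\to\Omega^1_\P\to\Omega^1_{\P_B}(\log\cX_B)\to\cN^\vee\to 0,
$$
where $\cN$ is the kernel of $T_B\oplus\O\to\O(d)$, $(v,g)\mapsto v(F)-gF$. The
last map is the split surjection $T_B\oplus\O_B\to R_d\ot\O_B$ followed by
evaluation. Hence $\cN$ is the direct sum of $M$ and a bundle coming from $B$.
Therefore $\cK^i$ has a filtration whose graded pieces are exterior tensor
products of bundles on $B$ with bundles $\Omega^a_\P\ot\wedge^bM^\vee(-d)$,
$a+b\leq i$. Since $B$ is affine, the claim follows from Serre duality on $\P$
and Claim \ref{koszul} with $r=4-j$ and $m=d$.
\medbreak

We write $H^\bullet(\P_B,\cX_B;-)$ for relative cohomology, that is, the
cohomology of the fiber of the restriction map.

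\begin{claim}\label{crys}
The Frobenius $\varphi$ has no eigenvector with eigenvalue $p^2$ on
$H^5_\crys(\P_B,\cX_B)\ot\Q$.
\end{claim}

Let $Z\cK^i$ and $B\cK^i$ be the sheaves of cycles and boundaries of the complex
$\cK^\bullet$. The Cartier isomorphisms of $\P_B$ and $\cX_B$ are compatible
with restriction. So restriction is surjective on the cohomology sheaves of the
de Rham complexes, hence also on closed forms, and we have exact sequences
$$
0\to Z\cK^i\to\cK^i\to B\cK^{i+1}\to 0,\qquad
0\to B\cK^{i+1}\to Z\cK^{i+1}\to\cK^{i+1}\to 0 .
$$
By Claim \ref{coh} and induction on $j$, they give $H^j(Z\cK^i)=0$ for
$j\leq 3$ and $i+j\leq 5$.

On a smooth $\F_p$-scheme the sequence of \'etale sheaves
$$
0\to\Omega^2_{\log}\to Z\Omega^2\overset{1-\mathrm{C}}{\lra}\Omega^2\to 0
$$
is exact, where $\mathrm{C}$ is the Cartier operator. Hence
$H^j(\P_B,\cX_B;\Omega^2_{\log})=0$ for $j\leq 3$. The sheaf
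$W_n\Omega^2_{\log}$ is functorially an iterated extension of copies of
$\Omega^2_{\log}$ (\cite{CTSS}, \S1.4). Taking the derived limit over $n$ we get
\begin{equation}\label{logvan}
H^j(\P_B,\cX_B;W\Omega^2_{\log})=0\quad\text{for }j\leq 3 .
\end{equation}

For a smooth $\F_p$-variety there is a functorial exact triangle
$$
R\Gamma(W\Omega^2_{\log})_\Q[-2]\lra R\Gamma_{\crys,\Q}
\overset{1-\varphi/p^2}{\lra}R\Gamma_{\crys,\Q}\lra .
$$
Indeed, write $\mathrm F$ and $\mathrm V$ for the operators of the de
Rham--Witt complex. Then $\varphi/p^2=p^{i-2}\mathrm F$ on $W\Omega^i$. For
$i=2$ the map $1-\mathrm F$ is a surjection of pro-sheaves with kernel
$W_\bullet\Omega^2_{\log}$ (\cite{Il1}, I.5.7.2). For $i\neq 2$ the map
$1-p^{i-2}\mathrm F$ is invertible up to a power of $p$, by a geometric series
in $p^{i-2}\mathrm F$ or in $p^{1-i}\mathrm V$. The claim follows from this
triangle and \eqref{logvan} for $j=3$.
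\medbreak

The family $\cX$ lifts to $\Z_p$, so $R^3f_{\crys*}(2)$ underlies an
overconvergent $F$-isocrystal $\cV$ on $A^\sm$ (\cite{Be}, Th.~5; \cite{Ts}).
By \cite{KM}, $\cV$ and $V$ have the same characteristic polynomials of
Frobenius at all closed points.

\begin{claim}\label{rig}
Frobenius fixes no nonzero vector in $H^1_\rig(B,\cV)$.
\end{claim}

Rationally, the relative cohomology of a fiber $(\P,X_b)$ is $H^3(X_b)$ in
degree $4$ and vanishes in all other degrees below $8$. The Leray spectral
sequence thus identifies $H^5_\crys(\P_B,\cX_B)(2)\ot\Q$ with the convergent
cohomology $H^1_\conv(B,\cV)$. By Claim \ref{crys} this group has no nonzero
fixed vector.

A fixed vector $\xi\in H^1_\rig(B,\cV)$ is the class of an extension
$0\to\cV\to\cV'\to\O\to 0$ of overconvergent isocrystals that admits a
Frobenius structure. By what we just proved, $\cV'$ has a convergent horizontal
section lifting $1$. Apply 2.4(a) to the morphism
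$H^0_\conv(B,\cV')\ot_{\Q_p}\O\to\cV'$. It shows that this section is
overconvergent. So $\xi=0$, which proves the claim.
\medbreak

Now let $B$ be as in the theorem and suppose that $H^1(\pi_1(B),V)\neq 0$. In
the rest of the proof a bar denotes base change to $\ol\F_p$. By 2.3(b) we have
$H^0(\ol B,V)=0$. So there is a nonzero class $\alpha\in H^1(\ol B,V)$ fixed by
Frobenius. It stays nonzero on every dense open subset. By \cite{Ke2} we may
therefore assume that there is a finite \'etale map $g:B\to\A^N$.

Consider the family of parametrized lines
$$
\lambda:\A^1\times(\A^N\times\A^N)\to\A^N,\qquad(\tau,u,v)\mapsto u+\tau v .
$$
This map is smooth and has a section. Put $E=\lambda^*g_*V$ and
$\cE=\lambda^*g_*\cV$. Choose a dense affine open $T\subset\A^N\times\A^N$ over
which 2.4(b) holds for $\cE$, and over which the sheaves $R^i\pi_*E$ are lisse
and commute with base change. The class
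$\lambda^*\alpha\in H^1(\A^1\times\ol T,E)$ is nonzero and fixed by Frobenius.
On the other hand $B\times_{\A^N}(\A^1\times T)$ is affine and smooth over
$A^\sm$. So Claim \ref{rig} gives
\begin{equation}\label{nofix}
H^1_\rig(\A^1\times T,\cE)^{\varphi=1}=0 .
\end{equation}

By Bertini's irreducibility theorem (\cite{Jo}, \S6), a connected finite \'etale
cover of $\A^N_{\ol\F_p}$ stays connected over the geometric generic line. As
$H^0(\ol B,V)=0$, it follows that $R^0\pi_*E=0$.

On a closed fiber of $\pi$ the objects $E$ and $\cE$ are pure of weight $-1$,
and their duals have the same $L$-function. For each of them $H^0$ has weight
$-1$, $H^1$ has weights $\geq 0$, and $H^2=0$. By the trace formula and duality,
$R^i\pi_*E$ and $R^i\pi_*\cE$ therefore have the same characteristic
polynomials for $i=0,1$. In particular $R^0\pi_*\cE=0$.

Let $J\subset R^1\pi_*E$ and $\cJ\subset R^1\pi_*\cE$ be the parts of weight
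$0$, which are the first steps of the weight filtrations. They too have the same
characteristic polynomials. We may view $\lambda^*\alpha$ as a nonzero invariant
section of $R^1\pi_*E$, and it lies in $J$.

The poles of $L(T,J^\vee,t)$ on the circle $|t|=p^{-\dim T}$ come exactly from
the top cohomology with compact support, because the other cohomology groups
have smaller weights. By duality these poles determine the eigenvalues of
Frobenius on $H^0(\ol T,J)$. The same holds for $\cJ$, and the two $L$-functions
agree. Hence $1$ is an eigenvalue of Frobenius on $H^0_\rig(T,\cJ)$, and so on
$H^0_\rig(T,R^1\pi_*\cE)=H^1_\rig(\A^1\times T,\cE)$. This contradicts
\eqref{nofix}.
\end{pf}

\begin{cor}\label{can}
Let $Z$ be a $1$-cycle of degree $e$ on $X$ and put $U=X-|Z|-C$. There is a
unique class $a_Z\in H^3(U,\ql(2))$ which is fixed by an open subgroup of $G$
and satisfies
$$
\partial a_Z=Z-\tfrac ed\,C .
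$$
\end{cor}

\begin{pf}
The cycle $Z-\frac edC$ has degree $0$, so its class in $H^4(X,\ql(2))$
vanishes. Let $L$ be a finite extension of $K$ over which the components of $Z$
are defined. Pulling back the localization sequence along this cycle gives an
extension of $\ql$ by $H^3(X,\ql(2))$ as representations of $\Aut(\ol K/L)$. It
is unramified on some variety with function field $L$. Finite radicial
surjections do not change fundamental groups. So the extension comes from
$\pi_1(B)$ for some $B$ \'etale over $A^\sm$, and it splits by Theorem \ref{GV}.
Uniqueness follows from 2.3(b).
\end{pf}

\section{Residues at double points}

Fix a $1$-cycle $Z=\sum n_jZ_j$ of degree $e$ on $X$. Choose a finite extension
$L$ of $K$ over which the $Z_j$ are defined and such that $\Aut(\ol K/L)$ fixes
$a_Z$. Let $A'$ be the normalization of $A$ in $L$. The $Z_j$ define an
$L$-point of a product of relative Hilbert schemes over $A'$. Let $S$ be the
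normalization of its closure. Then $S\to A'$ is projective and birational, and
$Z_j$ extends to a flat family $\cZ_j\subset\cX_S$. Let $\cU$ be the complement
of $\cC_S$ and the $\cZ_j$ in the smooth locus of $\cX_S\to S$. For a geometric
point $s$ of $S$ we write $X_s$, $C_s$, $U_s$ for the fibers, and
$Z_s=\sum n_j[\cZ_{j,s}]$.
\medbreak

Lift $s$ to the normalization of $S$ in $\ol K$. By 2.1 the class $a_Z$
specializes to a class
$$
a_s\in H^3(U_s,\ql(2)),\qquad
\partial a_s=Z_s-\tfrac ed\,C_s\ \text{ on the smooth locus of }X_s .
$$
Since $S$ is normal, any two lifts of $s$ are conjugate under $\Aut(\ol K/L)$.
So $a_s$ does not depend on the lift. In particular it is fixed by the
automorphisms of $s$ over $S$.

Let $R$ be a valuation ring with algebraically closed fraction field. Any
morphism $\Spec(R)\to S$ lifts to the normalization of $S$ in $\ol K$. If $t$
and $s$ are its generic and closed points, it follows that
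\begin{equation}\label{spa}
\spe(a_t)=a_s .
\end{equation}

Let $\cD\subset A\times(\P-\Lambda)$ be the variety of pairs $(F,P)$ such that
$P$ is a node of $F=0$. It is open in a vector bundle over $\P-\Lambda$, hence
irreducible. Put $\cD_S=\cD\times_AS$. For a geometric point $(s,P)$ of $\cD_S$,
the blow-up of $X_s$ at $P$ is smooth along the exceptional divisor
$\Theta\cong\P^1\times\P^1$. We define
$$
\rho(s,P)=\res_\Theta(a_s)\ \in\ H^2(\Theta,\ql(1))/\Pic(\Theta)
\cong(\ql/\Z)^{\oplus 2}.
$$
Note that we divide by $\Pic(\Theta)$ and not by $\Pic(\Theta)\ot\zl$. The order
of $\rho(s,P)$, which a priori may be infinite, depends only on the underlying
point of $\cD_S$.

\begin{thm}\label{two}
We have $2\rho(s,P)=0$ for every geometric point $(s,P)$ of $\cD_S$.
\end{thm}

We prepare three lemmas.

\begin{lem}\label{const}
The order of $\rho$ is constant on each connected component of $\cD_S$.
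\end{lem}

\begin{pf}
Since $\cD_S$ is noetherian, it suffices to compare a point with a
specialization of it. So take a morphism $\Spec(R)\to\cD_S$, with $R$, $t$, $s$
as in \eqref{spa}. Blow up $\cX_R$ along the section of nodes. This blow-up
commutes with passage to fibers, and it is smooth over $R$ along the exceptional
divisor $\Theta_R\cong(\P^1\times\P^1)_R$. We work in its smooth locus over $R$,
and denote strict transforms of cycles by a tilde. We have
$$
\partial a_t=\res_{\Theta_t}(a_t)+\wt Z_t-\tfrac ed\,C_t .
$$
The cycle $\wt Z_t$ specializes to $\wt Z_s+\theta$, where $\theta$ is a cycle
on $\Theta_s$ with integer coefficients. The curve $C_t$ specializes to $C_s$,
because the node stays outside $\Lambda$. By 2.1 and \eqref{spa} we get
$$
\res_{\Theta_s}(a_s)=\spe\big(\res_{\Theta_t}(a_t)\big)+[\theta].
$$
Finally $\spe:H^2(\Theta_t,\ql(1))\to H^2(\Theta_s,\ql(1))$ is an isomorphism
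which identifies the Picard groups.
\end{pf}

Let $y\in A$ be the generic point of the locus of products $QY$ of forms of
degrees $2$ and $d-2$. We use the same letter for a form and its hypersurface.
For a geometric point $t$ of $S$ over $y$ we have $X_t=Q\cup Y$, where $Q$, $Y$
and $\Sigma=Q\cap Y$ are smooth. The set $U_t\cap Q$ is the complement in $Q$ of
$\Sigma$ and of a closed subset of dimension $\leq 1$. So 2.2, applied to
$\Sigma\subset Q$, defines $\res_\Sigma(a_t)$.

\begin{lem}\label{neck}
We have $\res_\Sigma(a_t)\in\ql\cdot h$.
\end{lem}

\begin{pf}
We may take for $t$ an algebraic closure of the residue field of a point of $S$.
This residue field is finitely generated, and $Q$ and $Y$ are defined over a
finite extension $k$ of it. The class $a_t$ is fixed by $\Aut(\ol k/k)$, and
hence so is its residue. Now apply Lemma \ref{NL}.
\end{pf}

Over $\ol\F_p$ choose a cone $Q_0$ over a smooth quadric surface, with vertex
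$P_0\notin\Lambda$. Choose also a smooth hypersurface $Y_0$ of degree $d-2$
which contains neither $P_0$ nor $\Lambda$. Then $P_0$ is the only node of
$Q_0\cup Y_0$, and $(Q_0Y_0,P_0)$ defines a point $x$ of $\cD$.

\begin{lem}\label{reach}
Every connected component of $\cD_S$ maps onto $\cD$. It contains a point over
$x$ whose image in $S$ is a specialization of a point over $y$.
\end{lem}

\begin{pf}
The map $A'\to A$ is finite. It is universally open because $A$ is normal
(\cite{EGA}, 14.4.4). So $\cD_{A'}\to\cD$ is open and closed, and every
connected component of $\cD_{A'}$ maps onto $\cD$. By Zariski's connectedness
theorem the proper surjection $S\to A'$ has geometrically connected fibers.
Hence the connected components of $\cD_S$ are the preimages of those of
$\cD_{A'}$. This proves the first assertion.

In a given component of $\cD_{A'}$ choose a point $x'$ over $x$, and let $u$ be
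its image in $A'$. By going-down, $u$ is a specialization of a point $y'$ over
$y$. Lift $y'$ to $S$. By properness this lift specializes to a point of $S$
over $u$. Any point of $\cD_S$ lying over that point and over $x'$ has the
required properties.
\end{pf}

\noindent{\it Proof of Theorem \ref{two}.}
By Lemmas \ref{const} and \ref{reach} we may assume that $(s,P)$ lies over $x$,
and that there is a morphism $\Spec(R)\to S$ as in \eqref{spa} with $t$ over
$y$. By Gauss's lemma the equation of $\cX_R$ factors over $R$ as $QY$. Since
$Y_0$ is irreducible of degree $>2$, the quadric $Q_s$ is the cone with vertex
$P$, and $P\notin Y_s$.

Choose a hyperplane $H$ over $R$ such that $Q_s\cap Y_s\cap H_s$ is a curve. Put
$$
C'=Q\cap\Lambda,\qquad C''=Q\cap Y\cap H .
$$
These are flat families of complete intersection curves over $R$ which avoid
$P$. Let $Z'_t$ be the part of $Z_t$ whose components lie on $Q_t$ but not on
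$\Sigma$. By Lemma \ref{neck} we have $\res_\Sigma(a_t)=c\,h$ for some
$c\in\ql$. So the boundary of $a_t$ on $Q_t$ is the class of
$$
\zeta_t=Z'_t-\tfrac ed\,C'_t+c\,C''_t .
$$
By \eqref{sumres}, $\zeta_t$ is homologous to zero on $Q_t$. Hence
$\zeta_t=\partial b_t$ for a class $b_t$ on the complement of
$|Z'_t|\cup C'_t\cup C''_t$ in $Q_t$. Since $H^3(Q_t,\ql)=0$, the classes $b_t$
and $a_t$ agree on $U_t\cap Q_t$.

We now specialize inside the smooth locus of $Q$ over $R$. The class
$b_s=\spe(b_t)$ is defined on the complement of a curve in $Q_s-P$. Its boundary
there is $Z'_s-\frac edC'_s+c\,C''_s$, where $Z'_s$ is the specialization of
$Z'_t$. By \eqref{spa} it agrees with $a_s$ on $U_s\cap Q_s$. Thus
$r=\res_\Theta(a_s)$ is also the residue of $b_s$.

Let $\wt Q$ be the blow-up of $Q_s$ at $P$. It is smooth and projective. The
curves $C'_s$ and $C''_s$ have classes $h^2$ and $(d-2)h^2$ on $\wt Q$. So
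\eqref{sumres} reads
$$
i_*r+[\wt Z'_s]+\mu\,h^2=0\quad\text{in }H^4(\wt Q,\ql(2)),\qquad
\mu=c(d-2)-\tfrac ed .
$$
Intersect this relation with $h$. As $h|_\Theta=0$ and $h^3=2$, we obtain
$$
2\mu=-\deg Z'_s\in\Z .
$$
Next let $\gamma$ be a line in either ruling of $\Theta$. It is cut out by the
strict transform $\wt\Pi$ of a plane $\Pi\subset Q_s$. Intersecting with
$\wt\Pi$ we obtain
$$
r\cdot\gamma=-\wt\Pi\cdot\wt Z'_s-\mu\in\tfrac12\Z .
$$
The two rulings form a basis of the unimodular lattice $\Pic(\Theta)$. Hence
$2r\in\Pic(\Theta)$.
\hfill$\square$

\section{Proof of Theorems \ref{main} and \ref{mainAJ}}

For a $1$-cycle $Z$ on $X$, reduce $a_Z$ to coefficients in $\qzl(2)$. The
boundary of the reduction is supported on $C$. So the reduction extends uniquely
to a class
$$
\ol a_Z\in H^3(X-C,\qzl(2)).
$$
By the uniqueness in Corollary \ref{can}, the map $Z\mapsto\ol a_Z$ is additive
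and $G$-equivariant. Its image $I$ is therefore a $G$-submodule.

\begin{thm}\label{int}
For every $Z$ and every vanishing cycle $\delta$ as in 2.3 we have
$\langle\ol a_Z,\delta\rangle=0$.
\end{thm}

\begin{rem}\rm
The proof plays a constraint coming from one degeneration against the
irreducibility of monodromy modulo $\ell$. Bloch and Esnault \cite{BE} argued in
this way for the coniveau filtration, using reduction modulo $\ell$ as the
degeneration.
\end{rem}

\begin{pf}
Suppose that $\langle\ol a_Z,\delta\rangle\neq 0$. By \eqref{PL} the group $I$
contains $\ell^{-1}\delta$. By 2.3(a) it then contains the image of
$H^3(X,\Z/\ell(2))$. We show that this is impossible.

Let $Q$, $Y$, $F'$ be forms of degrees $2$, $d-2$, $d$ whose coefficients are
algebraically independent elements of an algebraically closed field $k$ of
characteristic $p$. Consider the hypersurface $QY+\epsilon F'=0$ over
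$k[[\epsilon]]$. Let $R$ be the valuation ring of an algebraic closure of
$k((\epsilon))$. The coefficients of $QY+\epsilon F'$ are algebraically
independent. So we can embed $\ol K$ in the fraction field of $R$ and identify
the cohomology of the geometric generic fiber with that of $X$. Put
$\Sigma=Q\cap Y$. Specialization, restriction to $Q-\Sigma-\Lambda$ and the
residue define
$$
\kappa\;:\;H^3(X-C,\qzl(2))\lra H^2(\Sigma,\qzl(1)).
$$
For any $1$-cycle, the corresponding $S$ is proper over $A$. So $\Spec(R)$ maps
to $S$, with its closed point lying over $y$. Lemma \ref{neck} and \eqref{spa}
therefore show that
\begin{equation}\label{small}
\kappa(I)\subset(\qzl)\cdot h .
\end{equation}

Now blow up the component $Y$ in the total space over $k[[\epsilon]]$. This does
not change the smooth locus. The result is a strictly semistable model. Its
special fiber $W_0$ is the union, along $\Sigma$, of $Q$ and the blow-up $\wt Y$
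of $Y$ in the smooth connected curve $Q=Y=F'=0$.

Take coefficients in $\Z/\ell$. The sheaves of nearby cycles are
$R^0\Psi=\Z/\ell$ and $R^1\Psi=\Z/\ell(-1)_\Sigma$, and the higher ones vanish.
Moreover $R\Psi|_Q=Rj_*\Z/\ell$ for $j:Q-\Sigma\hookrightarrow Q$ (see
\cite{RZ}). So there is an exact sequence
$$
H^3(X,\Z/\ell(2))\lra H^2(\Sigma,\Z/\ell(1))\lra H^4(W_0,\Z/\ell(2)),
$$
whose first map is, up to sign, specialization to $Q-\Sigma$ followed by the
residue.

The surface $\Sigma$ has no odd cohomology. Hence the last group embeds in
$H^4(Q)\oplus H^4(\wt Y)$, which has dimension $3$. The middle group has
dimension $b_2(\Sigma)\geq 62$, and it is the $\ell$-torsion subgroup of
$H^2(\Sigma,\qzl(1))$. Thus the image of $H^3(X,\Z/\ell(2))$ under $\kappa$ is
a finite group which is not cyclic. This contradicts \eqref{small}.
\end{pf}

\begin{cor}\label{one}
Suppose that $p\neq 2$ and $\ell=2$. Then $\rho(s,P)=0$ for every geometric
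point $(s,P)$ of $\cD_S$.
\end{cor}

\begin{pf}
By Lemmas \ref{const} and \ref{reach} we may assume that $(s,P)$ lies over the
generic point of $\cD$. Then $s$ lies over a point of codimension one of $A'$,
near which $S\to A'$ is an isomorphism. So we may take for $s$ the closed point
of a valuation ring as in 2.3.

By Theorem \ref{int} and \eqref{van}, the reduction of $a_s$ is the restriction
of a class in $H^3(X_s-C_s,\Q_2/\Z_2(2))$. On the blow-up at $P$ this class
extends across $\Theta$, so its residue is zero. This means that
$\res_\Theta(a_s)\in\Pic(\Theta)\ot\Z_2$. By Theorem \ref{two} the same residue
lies in $\frac12\Pic(\Theta)$. We conclude because $\Z_2\cap\frac12\Z=\Z$.
\end{pf}

\noindent{\it Proof of Theorem \ref{main}.}
If $p\neq 2$ take $\ell=2$ and $n=1$. If $p=2$ take $\ell=3$ and $n=2$. Let $Z$
be a $1$-cycle of degree $e$ on $X$. By Corollary \ref{one} and Theorem
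\ref{two} we have $n\rho=0$ on $\cD_S$.

Let $\Pi$ be the plane $x_0=x_1=0$. Consider the hypersurface
$$
x_0F_0+x_1F_1=0,
$$
where $F_0$ and $F_1$ are general forms of degree $d-1$ over $\ol\F_p$. To be
singular at a given point outside $\Pi$ imposes five independent linear
conditions on $(F_0,F_1)$. So the hypersurface is smooth outside $\Pi$. On $\Pi$
the curves $F_0=0$ and $F_1=0$ meet transversally, and not at the point
$\Pi\cap\Lambda$. Their intersection points are the singular points of the
hypersurface. They are nodes, since $x_0,x_1,F_0,F_1$ are local coordinates
there.

Let $s$ be a geometric point of $S$ over this hypersurface. Let $\wt X$ be the
blow-up of $X_s$ at all its nodes $P$, with exceptional divisors $\Theta_P$. It
is smooth and projective. The curve $C_s$ avoids the nodes and has class $h^2$.
So \eqref{sumres} gives
$$
\sum_Pi_*\res_{\Theta_P}(a_s)+[\wt Z_s]=\tfrac ed\,h^2
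\quad\text{in }H^4(\wt X,\ql(2)).
$$
Intersect with the strict transform $\wt\Pi$ of $\Pi$. We have
$\wt\Pi\cdot h^2=1$ and $n\,\res_{\Theta_P}(a_s)\in\Pic(\Theta_P)$. It follows
that
$$
\frac ed=\wt\Pi\cdot\wt Z_s+
\sum_P\wt\Pi|_{\Theta_P}\cdot\res_{\Theta_P}(a_s)\ \in\ \frac1n\,\Z .
$$
Thus $d$ divides $ne$. Since $\deg C=d$, this proves the theorem when $p\neq 2$
or $d$ is odd. In the remaining case it proves $\deg\CH_1(X)\subset\frac d2\Z$,
and Theorem \ref{frob} below gives equality.
\hfill$\square$
\bigbreak

\noindent{\it Proof of Theorem \ref{mainAJ}.}
Let $Z$ have degree $0$. Then $\ol a_Z$ has zero boundary, so it lies in
$H^3(X,\qzl(2))$. By Theorem \ref{int}, 2.3(a) and Poincar\'e duality it is
zero. Hence $a_Z$ belongs to the torsion-free group $H^3(U,\zl(2))$. It is a
lift of $Z$ in the localization sequence, and it is fixed by $\Aut(\ol K/L)$ for
a finite extension $L$ of $K$. So the extension which defines the Abel--Jacobi
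class of $Z$ splits over $L$.
\hfill$\square$

\section{Appendix: A cycle of degree $d/2$ in characteristic $2$}

On a smooth projective curve in characteristic $2$, the direct image of $\O$
under Frobenius, taken modulo $\O$, is a square root of the canonical bundle
(cf.~\cite{Mu}). A similar division by $2$ takes place on threefolds in
codimension two. It needs no genericity.

\begin{thm}\label{frob}
Let $X\subset\P^4$ be any smooth hypersurface of even degree $d$ over an
algebraically closed field of characteristic $2$. Then $X$ carries a $1$-cycle
of degree $d/2$.
\end{thm}

\begin{pf}
Let $E$ be the direct image of $\O_X$ under the absolute Frobenius morphism. It
is a vector bundle of rank $8$. The projection formula gives
$$
\chi(X,E(m))=\chi(X,\O_X(2m))\quad\text{for all }m\in\Z .
$$
We compute in $\ell$-adic cohomology, where $H^2$ and $H^4$ are spanned by $h$
and $h^2$. The Chern classes of $X$ are $c_1=(5-d)h$ and $c_2=(d^2-5d+10)h^2$.
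Put $\tau=(c_1^2+c_2)/12$. Apply the Riemann--Roch theorem to both sides and
compare the coefficients of $m^2$ and of $m$. This gives
$$
c_1(E)+4c_1=2c_1,\qquad
\mathrm{ch}_2(E)+\tfrac12c_1(E)c_1+8\tau=2\tau .
$$
Hence $c_1(E)=-2c_1$ and $\mathrm{ch}_2(E)=(c_1^2-c_2)/2$. Therefore
$c_2(E)=(3c_1^2+c_2)/2$, so the cycle $c_2(E)\in\CH_1(X)$ has degree
$$
\frac d2\,(4d^2-35d+85).
$$
For even $d$ this is an odd multiple of $d/2$. Subtracting a multiple of a plane
section gives a cycle of degree $d/2$.
\end{pf}

\end{document}
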